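\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\Amin}{A_{\min}}
\newcommand{\cgh}[1]{c^{\mathrm{GH}}_{#1}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Lagrangian capacity of toric domains\\ beyond aspherical Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
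\maketitle

\begin{abstract}
The Lagrangian capacity of a convex or concave toric domain $X_\Omega\subset\C^n$ is its diagonal $\delta_\Omega$. We extend this theorem to Lagrangians which are not aspherical. If $L\subset X_\Omega$ is a closed Lagrangian whose universal cover is spin and has homological dimension at most $h$, where $h\geq1$, then its minimal symplectic area is at most $\frac{h+1}{2}\delta_\Omega$. The constant is optimal for all $1\le h\le n-1$. The case $h=1$ includes every aspherical Lagrangian, orientable and spin or not. We deduce the bound from sharp comparisons with the Gutt--Hutchings capacities, one for each prime $p$. The comparison for $p=2$ holds for every closed Lagrangian. The proof is a $\Z/p$-equivariant version of Gromov's bubbling argument and uses neither gluing nor virtual perturbations.
\end{abstract}

\section{Introduction}

\subsection{Lagrangian capacities}

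Let $n\geq2$ and equip $\C^n$ with $\lambda=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$ and $\omega=d\lambda$. All Lagrangians are closed, connected and embedded. The \textbf{minimal symplectic area} and the \textbf{minimal holomorphic area} of a Lagrangian $L\subset\C^n$ are
\begin{align*}
\Amin(L)&:=\inf\{\omega(\sigma)\mid \sigma\in\pi_2(\C^n,L),\ \omega(\sigma)>0\},\\
\hbar(L)&:=\inf\{\omega(u)\mid u\colon(D,\partial D)\to(\C^n,L)\text{ is holomorphic and nonconstant}\},
\end{align*}
where $D$ is the closed unit disk. Thus $\Amin(L)\le\hbar(L)$. The number $\Amin(L)$ is the infimum of the positive periods of $\lambda|_L$, so it does not change if $\C^n$ is replaced by a star-shaped set $X\supset L$.

The \textbf{Lagrangian capacity} $c_L(X)$ is the supremum of $\Amin(L)$ over Lagrangian tori $L\subset X$. Enlarging the class of Lagrangians gives
\[
c_L(X)\le c_L^{\mathrm{asph}}(X)\le c_L^{\mathrm{spin}}(X)\le c_L^{\mathrm{all}}(X).
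\]
Here the suprema are taken over aspherical Lagrangians, over Lagrangians whose \emph{universal cover} is spin, and over all Lagrangians. The last two classes coincide for $n\le3$.

Let $\mu(z)=\pi(|z_1|^2,\dots,|z_n|^2)$. We study these capacities on convex and concave toric domains $X_\Omega=\mu^{-1}(\Omega)$ (Definition~\ref{def:toric}). Examples are the ellipsoids $E(a_1,\dots,a_n)=\{\sum_j\mu_j/a_j\le1\}$ and the balls $B^{2n}(a)=E(a,\dots,a)$. The \textbf{diagonal} of $X_\Omega$ is $\delta_\Omega:=\max\{a\mid(a,\dots,a)\in\Omega\}$. Every such domain is contained in $N(\delta_\Omega)$, where
\[
N(\delta):=\{z\in\C^n\mid \min\nolimits_j\pi|z_j|^2\le\delta\}.
\]

\subsection{Historical remarks}

Gromov \cite{Gro85} showed that $\hbar(L)$ is finite, and Chekanov \cite{Che98} bounded it by the displacement energy of $L$. Cieliebak--Mohnke \cite{CM18} introduced $c_L$, computed it for the ball and the cylinder, and conjectured its value on ellipsoids. Pereira \cite{Per22} proved that $c_L(X_\Omega)=\delta_\Omega$ for $4$-dimensional convex toric domains. He proved the same for all convex or concave toric domains, assuming a virtual perturbation scheme for linearized contact homology.

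The strongest earlier result is due to Faisal--Li \cite[Theorem 10 and Corollary 12]{FL26}. Using chain level string topology, they removed this assumption and showed that $\Amin(L)\le\delta_\Omega$ for every oriented, spin, aspherical Lagrangian $L\subset X_\Omega$. This follows from their inequality $k\Amin(L)\le\cgh{k}(X)$, which holds for such Lagrangians in any Liouville domain $X$ with $c_1(X)=0$. Here $\cgh{k}$ is the $k$th Gutt--Hutchings capacity \cite{GH18}.

The problem of treating other Lagrangians is raised in \cite[Remark 1.6]{CM18} and in \cite[Section 1.2]{FL26}. The bound $\delta_\Omega$ then fails: the ball $B^{2n}(1)$ has diagonal $1/n$, but it contains a Lagrangian with $\Amin=1/2$ (see \cite{SZ13}).

\subsection{Main results}

We show that the failure is controlled by the homology of the universal cover $\tilde L$. For a closed connected manifold $L$ and a prime $p$, define
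\[
h_p(L):=\max\big(\{1\}\cup\{i\mid H_i(\tilde L;\F_p)\neq0\}\big),\qquad h(L):=\liminf_{p\to\infty}h_p(L).
\]
If $L$ is aspherical, then $\tilde L$ is spin and $h(L)=1$. If $L\subset\C^n$ is any Lagrangian, then $\lambda|_L$ is not exact by Gromov's theorem. Hence $\tilde L$ is noncompact and $h_p(L)\le n-1$.

\begin{theorem}\label{thm:main}
Let $L\subset N(\delta)\subset\C^n$ be a Lagrangian whose universal cover is spin. Then
\[
\Amin(L)\le\hbar(L)\le\frac{h(L)+1}{2}\,\delta\le\frac n2\,\delta .
\]
In particular, this holds with $\delta=\delta_\Omega$ if $L$ lies in a convex or concave toric domain $X_\Omega$. For every $1\le h\le n-1$ there is such a Lagrangian, in a convex toric domain, with $h(L)=h$ and $\Amin(L)=\frac{h+1}{2}\delta_\Omega$.
\end{theorem}

For convex or concave toric domains, this is the limit as $p\to\infty$ of the following inequalities.

\begin{theorem}\label{thm:gh}
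Let $L$ be a Lagrangian in a convex or concave toric domain $X_\Omega$ and let $p$ be a prime. If $p$ is odd, assume that $\tilde L$ is spin. Then
\[
\hbar(L)\le\frac{\cgh{k}(X_\Omega)}{p}\qquad\text{whenever}\qquad 2k>(h_p(L)+1)(p-1).
\]
The range of $k$ is optimal for every $n$, every $p$ and every value of $h_p(L)$.
\end{theorem}

These results have the following consequences for capacities.

\begin{corollary}\label{cor:cap}
Let $X_\Omega\subset\C^n$ be a convex or concave toric domain and let $k=\lfloor n/2\rfloor+1$.
\begin{enumerate}
\item[(1)] $c_L(X_\Omega)=c_L^{\mathrm{asph}}(X_\Omega)=\delta_\Omega$.
\item[(2)] $c_L^{\mathrm{spin}}(X_\Omega)\le\frac n2\delta_\Omega$. Equality holds if $X_\Omega$ is concave and invariant under permutations of the coordinates. It also holds for every ellipsoid such that $1/a_j+1/a_{n+1-j}$ is independent of $j$.
\item[(3)] $c_L^{\mathrm{all}}(X_\Omega)\le\frac12\cgh{k}(X_\Omega)\le\frac{3n}{4}\delta_\Omega$.
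\item[(4)] If $a_1\le\dots\le a_n$ and $1/a_j+1/a_{n+1-j}\le2/a_k$ for all $j$, then $c_L^{\mathrm{all}}(E(a_1,\dots,a_n))=a_k/2$.
\item[(5)] For $m\geq2$, the capacity $c_L^{\mathrm{all}}(B^{2m}(1)\times\C^l)$ equals $1/2$ if $0\le l<m$ and equals $1$ if $l\geq m$.
\end{enumerate}
\end{corollary}

The case $l=0$ of (5) is the conjectured value recorded in \cite[Section 1.2]{FL26}. We also obtain a bound for Reeb chords (Corollary~\ref{cor:chord}).

Two questions remain open. We do not know whether Theorem~\ref{thm:main} holds when $\tilde L$ is not spin, which can happen only for $n\geq4$. In that case we have only the inequality for $p=2$ (see Remark~\ref{rmk:spin}). We also do not determine $c_L^{\mathrm{spin}}(X_\Omega)$ for every $\Omega$.

\subsection{Proof sketch}

We consider disks with contractible boundary in $L$ which solve an inhomogeneous Cauchy--Riemann equation with $2k$ real parameters. The problem is invariant under the group $G=\Z/p$ of rotations of $D$. If $p\hbar(L)>\cgh{k}(X_\Omega)$, then a sequence of solutions can form bubbles at no more than $p-1$ points of $\partial D$. Such a set of points is never $G$-invariant, and $2(p-1)$ further equivariant equations exclude all bubbling. What remains is a compact free $G$-manifold with boundary $L\times S^{q}$, where $q=2k-2p+1$. It shows that a class of constant loops vanishes in the $G$-equivariant homology of the loop space of $L$. A localization argument shows that this class does not vanish when $q\geq(h_p(L)-1)(p-1)$.

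Several ideas come from earlier work. The inhomogeneous equation is a variant of Gromov's \cite{Gro85}, and the use of Fourier modes follows Ekeland--Hofer \cite{EH90}. Viewing the moduli space as a chain in the loop space is due to Fukaya \cite{Fuk06}. The nonvanishing of the constant loop classes, for aspherical $L$ and in real $S^1$-equivariant homology, is the topological input of \cite{FL26}. Damian \cite{Dam12} used the homology of $\tilde L$ to bound Maslov numbers. Cyclic groups of large prime order appear in the contact nonsqueezing theorems of Chiu \cite{Chi17} and Fraser \cite{Fra16}. Our localization argument applies Smith theory to a finite piece of the cyclic model of the loop space \cite{Jon87}.

\subsection{Outline of the paper}

In \textbf{Section~\ref{sec:toric}} we describe toric domains by means of convex sets of weights. \textbf{Section~\ref{sec:loops}} contains the localization argument. In \textbf{Section~\ref{sec:disks}} we construct the moduli space and prove the basic inequality. In \textbf{Section~\ref{sec:comp}} we deduce the results above.

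\section{Toric domains}\label{sec:toric}

In this section we define the quantity which will bound the energy lost to bubbling, and compare it with the diagonal and with $\cgh{k}$. Inequalities between vectors are meant componentwise.

\begin{definition}\label{def:toric}
Let $\Omega$ be the closure of a bounded open subset of $\R^n_{>0}$, and assume that $\Omega$ is a neighbourhood of $0$ in $\R^n_{\geq0}$. The \textbf{toric domain} $X_\Omega=\mu^{-1}(\Omega)$ is \textbf{convex} if $\{x\in\R^n\mid(|x_1|,\dots,|x_n|)\in\Omega\}$ is convex, and \textbf{concave} if $\R^n_{\geq0}\setminus\Omega$ is convex. We allow corners.
\end{definition}

In both cases, $0\le y\le x$ and $x\in\Omega$ imply $y\in\Omega$. In the concave case this holds because a point $x\geq y$ with $x\ne y$ lies on the segment from $y$ to $y+t(x-y)$, and the latter point is outside $\Omega$ for large $t$. It follows that $X_\Omega\subset N(\delta_\Omega)$.

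By \cite[Theorems 1.6 and 1.14]{GH18},
\begin{align}
\cgh{k}(X_\Omega)&=\min\Big\{\max_{x\in\Omega}\ip vx\ \Big|\ v\in\Z^n_{\geq0},\ \textstyle\sum_jv_j=k\Big\}&&\text{if $X_\Omega$ is convex},\label{eq:convex}\\
\cgh{k}(X_\Omega)&=\max\Big\{[v]_\Omega\ \Big|\ v\in\Z^n_{>0},\ \textstyle\sum_jv_j=k+n-1\Big\}&&\text{if $X_\Omega$ is concave}.\label{eq:concave}
\end{align}
Here $[v]_\Omega:=\inf_{x\in U}\ip vx$, where $U$ is the closure of $\R^n_{\geq0}\setminus\Omega$.

\begin{definition}
A nonempty compact convex set $W\subset\R^n_{\geq0}$ is \textbf{$k$-admissible} if $\sum_j\lfloor w_j\rfloor\geq k$ for every $w\in W$. For a compact set $C\subset\R^n_{\geq0}$, let
\[
b_k(C):=\inf_{W}\ \max_{x\in C}\ \min_{w\in W}\ip wx,
\]
where the infimum is over $k$-admissible sets.
\end{definition}

\begin{lemma}\label{lem:weights}
The function $b_k$ is monotone under inclusion and has the following properties.
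\begin{enumerate}
\item[(1)] If $v\in\Z^n_{\geq0}$ and $\sum_jv_j=k$, then $b_k(C)\le\max_{x\in C}\ip vx$.
\item[(2)] $b_k(C)\le(k+n-1)\max_{x\in C}\min_jx_j$.
\item[(3)] If $X_\Omega$ is convex or concave, then $b_k(\Omega)\le\cgh{k}(X_\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity is clear. For (1), take $W=\{v\}$. For (2), take $W=\{w\geq0\mid\sum_jw_j=k+n-1\}$, which is $k$-admissible because $\lfloor w_j\rfloor>w_j-1$. The convex case of (3) follows from (1) and \eqref{eq:convex}.

We prove the concave case. Let $c>\cgh{k}(X_\Omega)$ and $0<t<1$. For $x\in\Omega$, there is $x'\in\Omega$ with $x'_j>tx_j$ for all $j$, so $tx\notin U$. Since $U$ is closed and convex, there is $w\in\R^n$ with $\ip w{tx}<[w]_\Omega$. Since $U+\R^n_{\geq0}\subset U$, we have $w\geq0$. After rescaling $w$, we have $[w]_\Omega=c$ and $\ip wx<c/t$. By compactness, finitely many of these vectors $w$ suffice for all $x\in\Omega$. Let $W$ be their convex hull. The function $[\,\cdot\,]_\Omega$ is concave, so it is at least $c$ on $W$.

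Suppose that $w\in W$ satisfies $\sum_j\lfloor w_j\rfloor\le k-1$. Then there is $v\in\Z^n_{>0}$ with $v\geq w$ and $\sum_jv_j=k+n-1$. This gives $[v]_\Omega\geq c$, contradicting \eqref{eq:concave}. Hence $W$ is $k$-admissible and $b_k(\Omega)\le c/t$. Now let $t\to1$ and $c\to\cgh{k}(X_\Omega)$.
\end{proof}

\section{Equivariant homology of the loop space}\label{sec:loops}

In this section, $L$ is any closed connected $n$-manifold, $p$ is a prime, $G=\Z/p$ and $h=h_p(L)$. Let $\Gamma$ be the deck group of $\tilde L\to L$. The space of contractible loops in $L$ is
\[
\Lambda:=C^0(\R/\Z,\tilde L)/\Gamma .
\]
The generator of $G$ acts on it by $\gamma\mapsto\gamma(\cdot+1/p)$. We identify $L$ with the set of constant loops.

The spaces below are quotients of free $\Gamma$-spaces, and the $G$-actions come from actions commuting with $\Gamma$. The orientation character $\Gamma\to\{\pm1\}$ therefore defines on them a $G$-equivariant local system $o$ with fibre $\F_p$. All homology groups in this section have coefficients in $o$, and $H^G_*$ denotes Borel equivariant homology.

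\begin{theorem}\label{thm:loops}
If $q\geq\max\{1,(h-1)(p-1)\}$, then $H^G_{n+q}(L)\to H^G_{n+q}(\Lambda)$ is injective.
\end{theorem}

We will evaluate a loop at $p$ moving points. Let $Y:=\tilde L^p/\Gamma$, where $\Gamma$ acts diagonally and $G$ acts by $[x_1,\dots,x_p]\mapsto[x_2,\dots,x_p,x_1]$. For $i\in\Z/p$, let $Y_i:=\{x_i=x_{i+1}\}\subset Y$. A fixed point of $G$ has the form $[x,\tau x,\dots,\tau^{p-1}x]$, where $\tau\in\Gamma$ and $\tau^p=1$. Hence
\[
Y^G=L\sqcup L',
\]
where $L$ is the diagonal ($\tau=1$) and $L'$ has dimension at most $n$ and is disjoint from every $Y_i$.

Triangulate $L$ and order the vertices. Then $\tilde L$, $\tilde L^p$ and $Y$ are realizations of finite dimensional simplicial sets, $G$ acts simplicially on $Y$, and $Y_i$, $L$ and $L'$ are subcomplexes.

The positions of the $p$ points are parametrized by
\[
P:=\Big\{(t_i)_{i\in\Z}\in\R^{\Z}\ \Big|\ t_i\le t_{i+1},\ \ t_{i+p}=t_i+1,\ \ \sum_{i=1}^p(t_i-i/p)=0\Big\}.
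\]
This is a $(p-1)$-simplex with barycentric coordinates $t_{i+1}-t_i$ and facets $P_i:=\{t_i=t_{i+1}\}$. The generator of $G$ acts by $(t_i)\mapsto(t_{i+1}-1/p)$. Define $G$-invariant subcomplexes of $P\times Y$ by
\[
Z:=\bigcup_{i\in\Z/p}P_i\times Y_i,\qquad B:=Z\cup(P\times Y^G).
\]
Since $Z\cap(P\times Y^G)=\partial P\times L$, excision gives
\begin{equation}\label{eq:excision}
H_*(B,Z)=H_*\big((P,\partial P)\times L\big)\oplus H_*(P\times L'),
\end{equation}
and the same holds for $H^G_*$.

\begin{lemma}\label{lem:vanishing}
Let $i_0:=n+\max\{h(p-1),p\}$. Then $H^G_i(P\times Y,B)=0$ for $i>i_0$.
\end{lemma}

\begin{proof}
We first prove the nonequivariant statement. For $I\subset\Z/p$, write $P_I=\bigcap_{i\in I}P_i$ and $Y_I=\bigcap_{i\in I}Y_i$, with $P_\varnothing=P$ and $Y_\varnothing=Y$. There is a Mayer--Vietoris spectral sequence
\[
E^1_{s,l}=\bigoplus_{|I|=s}H_l(P_I\times Y_I)\ \Longrightarrow\ H_{s+l}(P\times Y,Z).
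\]
If $s=p$, then $P_I$ is empty. If $s<p$, then $P_I$ is contractible and $Y_I\cong\tilde L^{p-s}/\Gamma$ is a bundle over $L$ with fibre $\tilde L^{p-1-s}$. By the K\"unneth formula and the Serre spectral sequence, $E^1_{s,l}=0$ for $l>n+h(p-1-s)$. Since $h\geq1$, we obtain $H_i(P\times Y,Z)=0$ for $i>n+h(p-1)$. By \eqref{eq:excision}, $H_{i-1}(B,Z)=0$ for $i>n+p$. The sequence of the triple now gives $H_i(P\times Y,B)=0$ for $i>i_0$.

The group $G$ permutes the cells outside $B$ freely. So the cellular chain complex $C_*$ of $(P\times Y,B)$ is a bounded complex of free $\F_p[G]$-modules, and its coinvariants compute $H_*^G(P\times Y,B)$. We have shown that
\[
0\to\dots\to C_{i_0+2}\to C_{i_0+1}\to C_{i_0}
\]
is exact. Free $\F_p[G]$-modules of any rank are injective, so this sequence splits, by induction from the left. It therefore stays exact after taking coinvariants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
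Let $i=n+q+p-1$, so that $i\geq i_0$. Consider the equivariant maps
\[
(P,\partial P)\times L\longrightarrow(P,\partial P)\times\Lambda\xrightarrow{\ \mathrm{ev}\ }(P\times Y,Z),\qquad
\mathrm{ev}(t,[\gamma]):=\big(t,[\gamma(t_1),\dots,\gamma(t_p)]\big).
\]
Their composition is the inclusion, which factors through $(B,Z)$. It is injective on $H_i^G$, by \eqref{eq:excision} and because $H^G_{i+1}(P\times Y,B)=0$. So the first map is injective on $H_i^G$. The simplex $P$ is equivariantly a disk in a $(p-1)$-dimensional representation of $G$, which is orientable over $\F_p$. The Thom isomorphism identifies the first map on $H_i^G$ with $H^G_{n+q}(L)\to H^G_{n+q}(\Lambda)$.
\end{proof}

\section{Moduli spaces of disks}\label{sec:disks}

The goal of this section is the following inequality.

\begin{theorem}\label{thm:key}
Let $L\subset\C^n$ be a Lagrangian, let $p$ be a prime and let $2k>(h_p(L)+1)(p-1)$. If $p$ is odd, assume that $\tilde L$ is spin. Then $p\,\hbar(L)\le b_k(\mu(L))$.
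\end{theorem}

Write $\hbar=\hbar(L)$, and assume for the rest of the section that $b_k(\mu(L))<p\hbar$. The hypothesis on $k$ implies that $k\geq p$ and
\begin{equation}\label{eq:q}
q:=2k-2p+1\geq\max\{1,(h_p(L)-1)(p-1)\}.
\end{equation}
We will contradict Theorem~\ref{thm:loops}.

We identify $\partial D$ with $\R/\Z$ by $z=e^{2\pi it}$. Integrals without a domain and $L^2$-norms are taken over $\R/\Z$. The group $G=\Z/p$ acts on functions, forms and measures on $D$ by pullback under rotations.

For a smooth loop $\gamma$ in $\C^n$ with Fourier coefficients $\hat\gamma(m)$, let $\A(\gamma)=\int\gamma^*\lambda$. For a smooth $\phi\colon\R/\Z\to\R^n$, let $e^{2\pi i\phi}$ be the diagonal matrix with entries $e^{2\pi i\phi_j}$. Direct computation gives
\begin{equation}\label{eq:action}
\A(\gamma)=\pi\sum_{m\in\Z}m|\hat\gamma(m)|^2,\qquad
\A(e^{2\pi i\phi}\gamma)=\A(\gamma)+\int\ip{\dot\phi}{\mu(\gamma)}\,dt .
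\end{equation}
For a map $u\colon D\to\C^n$, we write $\A(u)=\A(u|_{\partial D})=\int_Du^*\omega$.

\subsection{The equation}

We start by making three choices.

\emph{Weights.} Choose a $k$-admissible set $W$ such that the concave function $x\mapsto\min_{w\in W}\ip wx$ on $\R^n$ is less than $p\hbar$ on $\mu(L)$. After translating $W$ by a small positive multiple of $(1,\dots,1)$, we may also assume that
\begin{equation}\label{eq:pairs}
\#\{(j,m)\mid 1\le j\le n,\ m\in\Z,\ 1\le m<w_j\}\geq k\qquad\text{for every }w\in W.
\end{equation}
Mollify the concave function and subtract its value at $0$. Since $W$ is convex, we obtain a smooth concave function $H\colon\R^n\to\R$ with
\begin{equation}\label{eq:H}
H(0)=0,\qquad\nabla H(\R^n)\subset W,\qquad\max_LH\circ\mu<p\hbar .
\end{equation}
Let $r=\max_{z\in L}|z|$ and choose an integer $K\geq\max_{w\in W}|w|$. Then choose an integer $M$ so large that
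\begin{equation}\label{eq:c}
c:=\max_LH\circ\mu+K\big(8\pi^2Kr^4/M\big)^{1/2}<p\hbar .
\end{equation}

\emph{Parameters.} Let $T$ be the space of real trigonometric polynomials on $\partial D$ with mean zero and degree at most $p-1$. Let
\[
E:=T\oplus\C^{k-p+1},
\]
where the generator of $G$ acts on the second summand by $e^{2\pi i/p}$. Give $E$ an invariant inner product and write $\xi_T$ for the $T$-component of $\xi\in E$. Then $\dim T=2(p-1)$ and $\dim E=2k$. The group $G$ preserves the orientations of $T$ and $E$, and it acts freely on the unit sphere $S(E)$.

\emph{Inhomogeneous terms.} Let $V$ be the complex span of the functions $\bar z^me_j\colon D\to\C^n$, for $1\le m\le K$ and $1\le j\le n$. Choose a smooth equivariant map
\[
f=\sum_{j,m}f_{jm}\,\bar z^me_j\colon S(E)\to V
\]
such that at each point fewer than $k$ of the coefficients $f_{jm}$ vanish. A generic $f$ has this property. Indeed, the $f_{jm}$ are sections of complex line bundles over the $(2k-1)$-manifold $S(E)/G$, and the sum of any $k$ of these bundles has real rank $2k$.

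Choose smooth nonnegative functions $\beta$, $\rho$, $\kappa$ on $\R$ such that:
\begin{enumerate}
\item[(1)] $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[3,\infty)$;
\item[(2)] $\rho=0$ on $(-\infty,3]$ and $\rho(s)\to\infty$ as $s\to\infty$;
\item[(3)] $\kappa(s)>0$ if and only if $s>0$.
\end{enumerate}
For $\xi\in E$ and $w\in W$, define
\[
F(\xi,w):=\rho(|\xi|)\sum_{j,m}\kappa(w_j-m)\,f_{jm}(\xi/|\xi|)\,\bar z^me_j\in V .
\]
By \eqref{eq:pairs}, the sum never vanishes. By compactness, there is $\varepsilon>0$ such that
\begin{equation}\label{eq:proper}
\|F(\xi,w)\|_{L^2}\geq\varepsilon\rho(|\xi|)\qquad\text{for all }\xi\in E,\ w\in W.
\end{equation}

Let $\mathcal B$ be the Hilbert manifold of maps $u\colon(D,\partial D)\to(\C^n,L)$ of class $W^{2,2}$ whose boundary loop is contractible in $L$. Let $\mathcal E$ be the Hilbert space of $\C^n$-valued $(0,1)$-forms on $D$ of class $W^{1,2}$. Denote by $\Pi$ the orthogonal projection of $L^2(\R/\Z,\R^n)$ onto the trigonometric polynomials of degree at most $M$. For $u\in\mathcal B$, define
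\[
y_u:=\Pi(\mu\circ u|_{\partial D}),\qquad w_u:=\Pi(\nabla H\circ y_u),\qquad\bar w_u:=\int w_u\,dt=\int\nabla H(y_u)\,dt\in W .
\]
Let $\phi_u\colon D\to\R^n$ be the harmonic function with $\phi_u(0)=0$ and $\dot\phi_u=w_u-\bar w_u$ on $\partial D$. All of these are smooth equivariant maps from $\mathcal B$ to finite dimensional spaces.

\begin{definition}
For $(u,\xi)\in\mathcal B\times E$, let $g:=e^{2\pi i\beta(|\xi|)\phi_u}$ and
\[
\mathcal S(u,\xi):=g^{-1}\dbar\big(gu-F(\xi,\bar w_u)\big)\in\mathcal E .
\]
The \textbf{moduli space} is $\mathcal M:=\mathcal S^{-1}(0)$.
\end{definition}

If $W$ is a single point, which suffices for convex toric domains, then $g=1$ and $F$ depends only on $\xi$. In general, $g$ lets the weight vary along the boundary loop.

The map $\mathcal S$ is smooth and equivariant. Its derivative in the direction of $\mathcal B$ is a compact perturbation of $\dbar\colon T_u\mathcal B\to\mathcal E$. The Maslov index of $u$ is zero, so this operator is Fredholm of index $n$ \cite[Theorem C.1.10]{MS12}. If $(u,\xi)\in\mathcal M$, then $u$ solves
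\begin{equation}\label{eq:affine}
\dbar u+au=b,\qquad a=g^{-1}\dbar g,\quad b=g^{-1}\dbar F .
\end{equation}
The coefficients are smooth, so $u$ is smooth on $D$ by elliptic regularity \cite[Appendix B]{MS12}.

\subsection{Energy estimates}

\begin{lemma}\label{lem:apriori}
Let $(u,\xi)\in\mathcal M$.
\begin{enumerate}
\item[(1)] If $|\xi|\le3$, then $u$ is constant.
\item[(2)] The quantities $|\xi|$, $\sup_D|u|$ and $\int_D|du|^2$ are bounded uniformly on $\mathcal M$.
\item[(3)] $\int\ip{w_u}{\mu(u)}\,dt\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=gu$, $y=y_u$, $\bar y=\int y\,dt$ and $\beta=\beta(|\xi|)$. The boundary of $u$ is contractible in $L$, so $\A(u)=0$. Therefore
\begin{align*}
\A(v)&=\beta\int\ip{w_u-\bar w_u}{\mu(u)}\,dt&&[\text{by \eqref{eq:action}}]\\
&=\beta\int\ip{\nabla H(y)}{y-\bar y}\,dt&&[\text{$\Pi$ is self-adjoint}]\\
&=\beta\int\ip{\nabla H(y)-\nabla H(\bar y)}{y-\bar y}\,dt&&[\text{$y-\bar y$ has mean zero}]\\
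&\le0&&[\text{$H$ is concave}].
\end{align*}

We prove (1). In this case $F=0$, so $v$ is holomorphic with nonpositive area, and hence constant. Then $\mu(u)=\mu(v)$ is constant, so $\phi_u=0$ and $u=v$.

We prove (2). Since $v-F$ is holomorphic, $v$ is harmonic, and $|u|=|v|\le r$ on $D$ by the maximum principle. The negative Fourier part of $v|_{\partial D}$ is $F$. So $\|F\|_{L^2}\le r$, and \eqref{eq:proper} bounds $|\xi|$. Moreover, $\A(v)\le0$ and \eqref{eq:action} give
\[
\int_D|dv|^2=2\pi\sum_m|m||\hat v(m)|^2\le4\pi\sum_{-K\le m<0}|m||\hat v(m)|^2\le4\pi Kr^2 .
\]
Since $\|w_u\|_{L^2}\le K$, the function $\phi_u$ lies in a bounded subset of a finite dimensional space. Hence the energy of $u=g^{-1}v$ is bounded too.

We prove (3). On the ball of radius $r$, the map $\mu$ is $2\pi r$-Lipschitz. Thus $\int_D|d(\mu\circ v)|^2\le16\pi^3Kr^4$. By Dirichlet's principle, the Fourier coefficients $\hat\mu(m)$ of $\mu\circ u|_{\partial D}=\mu\circ v|_{\partial D}$ satisfy $\sum_m|m||\hat\mu(m)|^2\le8\pi^2Kr^4$. It follows that $\|\mu(u)-y\|^2_{L^2}\le8\pi^2Kr^4/M$. Finally,
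\begin{align*}
\int\ip{w_u}{\mu(u)}\,dt&=\int\ip{\nabla H(y)}{y}\,dt&&[\text{$\Pi$ is self-adjoint}]\\
&\le\int H(y)\,dt&&[\text{$H$ is concave and $H(0)=0$}]\\
&\le\max_LH\circ\mu+K\|\mu(u)-y\|_{L^2}&&[\text{$H$ is $K$-Lipschitz}]\\
&\le c&&[\text{by \eqref{eq:c}}].\qedhere
\end{align*}
\end{proof}

\subsection{Compactness}

The \textbf{energy measure} of $u$ is $e(u):=\frac12|du|^2\,dx\,dy$. We use Gromov compactness in the following form.

\begin{theorem}[{\cite{Gro85}, \cite[Theorems 4.1.2 and 4.6.1]{MS12}}]\label{thm:gromov}
Let $u_\nu\colon(D,\partial D)\to(\C^n,L)$ be uniformly bounded smooth maps of bounded energy. Assume that $\dbar u_\nu+a_\nu u_\nu=b_\nu$, where $a_\nu$ and $b_\nu$ converge in $C^\infty(D)$. Then there are a finite set $S\subset\partial D$ and a smooth map $u_\infty\colon(D,\partial D)\to(\C^n,L)$ such that, along a subsequence, $u_\nu\to u_\infty$ in $C^\infty_{\mathrm{loc}}(D\setminus S)$ and
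\[
e(u_\nu)\rightharpoonup e(u_\infty)+\sum_{\zeta\in S}m_\zeta\delta_\zeta,\qquad m_\zeta\geq\hbar .
\]
\end{theorem}

As usual, the cited results are applied to the graphs of the $u_\nu$. The lower order terms disappear under rescaling, so the bubbles are holomorphic for the standard complex structure. Since $\C^n$ has no nonconstant holomorphic spheres, they are disks attached at boundary points.

\begin{lemma}\label{lem:few}
Let $(u_\nu,\xi_\nu)\in\mathcal M$ be a sequence. Along a subsequence, $\xi_\nu$ converges and the conclusion of Theorem~\ref{thm:gromov} holds with $\#S\le p-1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}, we may assume that $\xi_\nu\to\xi$ and that $w_{u_\nu}$ converges to a trigonometric polynomial $w$, with mean $\bar w\in W$. Then $g_\nu\to g$ and $F_\nu\to F=F(\xi,\bar w)$ in $C^\infty(D)$, and Theorem~\ref{thm:gromov} applies to \eqref{eq:affine}. Assume that $S\neq\varnothing$. Then $u_\nu$ is eventually nonconstant, so $\beta(|\xi_\nu|)=1$.

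We have $\A(u)=\int_De(u)-2\int_D|\partial_{\bar z}u|^2\,dx\,dy$, and $\partial_{\bar z}u_\nu$ is uniformly bounded by \eqref{eq:affine}. Passing to the limit in $\A(u_\nu)=0$ gives $\A(u_\infty)=-\sum_\zeta m_\zeta$.

The map $gu_\infty-F$ is holomorphic. By the choice of $\kappa$, the $j$th component of $gu_\infty$ has no Fourier modes below $-\bar w_j$. Hence \eqref{eq:action} gives $\A(gu_\infty)\geq-\int\ip{\bar w}{\mu(u_\infty)}\,dt$. Then
\begin{align*}
\hbar\cdot\#S&\le-\A(u_\infty)&&[\text{since $m_\zeta\geq\hbar$}]\\
&=-\A(gu_\infty)+\int\ip{w-\bar w}{\mu(u_\infty)}\,dt&&[\text{by \eqref{eq:action}}]\\
&\le\int\ip{w}{\mu(u_\infty)}\,dt&&[\text{by the bound above}]\\
&=\lim_{\nu}\int\ip{w_{u_\nu}}{\mu(u_\nu)}\,dt&&[\text{by dominated convergence}]\\
&\le c<p\hbar&&[\text{by Lemma~\ref{lem:apriori} and \eqref{eq:c}}].\qedhere
\end{align*}
\end{proof}

We now construct the equations which exclude bubbling.

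\begin{proposition}\label{prp:cut}
There is a smooth equivariant map $\Theta\colon\mathcal B\to T$ such that the map
\[
\mathcal F\colon\mathcal B\times E\to\mathcal E\oplus T,\qquad
\mathcal F(u,\xi):=\Big(\mathcal S(u,\xi),\ \big(1-\beta(|\xi|)\big)\xi_T+\beta(|\xi|)\Theta(u)\Big)
\]
has compact zero set.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the weak closure of $\{e(u)\mid(u,\xi)\in\mathcal M\}$ in the space of measures on $D$. It is compact, metrizable and $G$-invariant. Let $S(\eta)$ be the set of atoms of $\eta\in\mathcal K$. By Lemma~\ref{lem:few}, $S(\eta)$ consists of at most $p-1$ points of $\partial D$, each of mass at least $\hbar$. For $\theta\in T$, let
\[
\mathcal K_\theta:=\{\eta\in\mathcal K\mid\theta>0\text{ on }S(\eta)\}.
\]

We show that $\mathcal K_\theta$ is open. Suppose that $\eta_i\to\eta$ and that $\zeta_i\in S(\eta_i)$ satisfies $\theta(\zeta_i)\le0$. Along a subsequence, $\zeta_i\to\zeta$. From $\eta_i\geq\hbar\delta_{\zeta_i}$ we get $\eta\geq\hbar\delta_\zeta$, and so $\eta\notin\mathcal K_\theta$.

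We show that the sets $\mathcal K_\theta$ cover $\mathcal K$. A measure without atoms lies in all of them. If $S(\eta)\neq\varnothing$, then $Q(z)=\prod_{\zeta\in S(\eta)}|z-\zeta|^2$ is a trigonometric polynomial on $\partial D$ of degree at most $p-1$. It has positive mean and vanishes on $S(\eta)$. So $\eta\in\mathcal K_\theta$ for $\theta=\int Q\,dt-Q\in T$.

By compactness and the definition of the weak topology, there are finitely many $\theta_\alpha\in T$ and nonnegative functions $\chi_\alpha$ on the space of measures with the following properties. Each $\chi_\alpha(\eta)$ is a smooth function of finitely many integrals $\int_D\psi\,d\eta$ with $\psi\in C^0(D)$. Each $\chi_\alpha$ vanishes on $\mathcal K\setminus\mathcal K_{\theta_\alpha}$, and $\sum_\alpha\chi_\alpha>0$ on $\mathcal K$. Define
\[
\Theta_0(\eta):=\sum_{\sigma\in G}\sum_\alpha\chi_\alpha(\sigma^*\eta)\;\theta_\alpha\circ\sigma^{-1}\in T,\qquad\Theta(u):=\Theta_0(e(u)).
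\]
Then $\Theta_0$ is weakly continuous and $\Theta$ is smooth and equivariant. For $\eta\in\mathcal K$, the function $\Theta_0(\eta)$ is positive on $S(\eta)$. In particular, $\Theta_0(\eta)\neq0$ if $\eta$ has an atom.

Take a sequence in $\mathcal F^{-1}(0)$ and a subsequence as in Lemma~\ref{lem:few}, with $e(u_\nu)\rightharpoonup\eta$. If $S\neq\varnothing$, then eventually $|\xi_\nu|>3$, so $\Theta_0(e(u_\nu))=0$. This gives $\Theta_0(\eta)=0$, which is impossible. So $S=\varnothing$, and the subsequence converges in $C^\infty(D)\times E$.
\end{proof}

\subsection{Transversality and orientations}

Let $\mathcal X:=\mathcal B\times\{|\xi|\geq1\}$. The group $G$ acts freely on $\mathcal X$ and the zero set of $\mathcal F$ is compact. For these two reasons, a finite dimensional perturbation gives transversality.

\begin{lemma}\label{lem:manifold}
There is a compact $G$-invariant submanifold $\mathcal N\subset\mathcal X$ of dimension $n+q+1$ whose boundary is $L\times S^q$. Here $L$ is the set of constant disks and $S^q$ is the unit sphere of $\C^{k-p+1}$. The $\F_p$-orientation system of $\mathcal N$ is equivariantly isomorphic to the pullback of $o$ under the map $\mathcal N\to\Lambda$, $(u,\xi)\mapsto u|_{\partial D}$.
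\end{lemma}

\begin{proof}
The map $\mathcal F$ is Fredholm of index $n+2k-2(p-1)=n+q+1$. For $|\xi|\le2$, it is $(u,\xi)\mapsto(\dbar u,\xi_T)$. At a constant disk $x\in L$, the operator $\dbar$ is surjective with kernel $T_xL$. So in this region $\mathcal F$ is transverse to zero, and its zeros are the pairs with $u$ constant and $\xi_T=0$.

Fredholm maps are locally proper. Hence the compact set $\mathcal F^{-1}(0)\cap\{|\xi|\geq2\}$ has an invariant open neighbourhood $\mathcal U\subset\{|\xi|>3/2\}$ on whose closure $\mathcal F$ is proper. Consider equivariant maps of the form $\sum_{\sigma\in G}(\chi\circ\sigma^{-1})\,\sigma v$. Here $v\in\mathcal E\oplus T$, and $\chi$ is a smooth bump function supported in $\mathcal U$ whose translates have disjoint supports. Since the action is free, finitely many such maps $s_1,\dots,s_l$ span the cokernel of $d\mathcal F$ at every zero in $\mathcal X$.

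For $\tau\in\R^l$, let $\mathcal F_\tau=\mathcal F+\sum_i\tau_is_i$. The $s_i$ are bounded, have finite dimensional range and are supported in $\mathcal U$. By properness, $\mathcal F_\tau^{-1}(0)\cap\mathcal X$ is compact, and it lies in any given neighbourhood of $\mathcal F^{-1}(0)$ once $\tau$ is small. So for small $\tau$ the zeros of $(u,\xi,\tau)\mapsto\mathcal F_\tau(u,\xi)$ form a finite dimensional manifold. By Sard's theorem, $\mathcal F_\tau$ is transverse to zero for some small $\tau$. Let $\mathcal N=\mathcal F_\tau^{-1}(0)\cap\mathcal X$.

It remains to discuss orientations, and we may assume that $p$ is odd. The derivative of $\mathcal F_\tau$ differs from $(\dot u,\dot\xi)\mapsto(\dbar\dot u,0)$ by a compact operator, and the linear homotopy between them is equivariant. Since $G$ preserves the orientations of $E$ and $T$, the orientation system of $\mathcal N$ is that of the determinant line bundle $\det\dbar$ over $\mathcal B$.

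We use the following standard fact \cite[Theorem 1.1]{Geo13}: $\det\dbar$ is orientable along a loop of disks if $w_1(TL)$ and $w_2(TL)$ pull back to zero on the torus swept out by their boundaries. Let $\tilde{\mathcal B}\to\mathcal B$ be the $\Gamma$-cover consisting of disks together with a lift of the boundary loop to $\tilde L$. It is connected, since $\tilde L$ is simply connected and $\C^n$ is convex. Since $\tilde L$ is spin, $\det\dbar$ is orientable over $\tilde{\mathcal B}$. So $\Gamma\times G$ acts on its two orientations through a character. We compute this character on the constant disks, where $\det\dbar=\det T\tilde L$. It is the orientation character on $\Gamma$ and it is trivial on $G$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
By Lemma~\ref{lem:manifold}, the compact manifold $\mathcal N/G$ has a relative fundamental class with coefficients in $o$. Hence the fundamental class of its boundary $L\times(S^q/G)$ vanishes in $H_{n+q}(\mathcal N/G;o)=H^G_{n+q}(\mathcal N;o)$. Its image in $H^G_{n+q}(\Lambda;o)$ vanishes as well.

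On the boundary, the map to $\Lambda$ is the projection to $L$ followed by the inclusion of the constant loops. The image of the fundamental class in $H^G_{n+q}(L;o)=H_{n+q}(L\times BG;o)$ is $\pm[L]\times[S^q/G]$. This class is nonzero, because the lens space $S^q/G$ generates $H_q(BG;\F_p)=\F_p$. By \eqref{eq:q}, this contradicts Theorem~\ref{thm:loops}.
\end{proof}

\begin{remark}\label{rmk:spin}
The spin hypothesis was used only to orient $\mathcal N$. Without it, $o$ must be twisted by the transgression of $w_2(TL)$. Such a twist makes the homology of $\Lambda$ vanish in odd characteristic (compare \cite{AFO17}), so this argument cannot remove the hypothesis.
\end{remark}

\section{Computations}\label{sec:comp}

We now prove the results of the introduction. The lower bounds come from a classical Lagrangian, which Swoboda--Ziltener \cite{SZ13} used for a similar purpose.

\begin{example}\label{exa:quadric}
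Let $2\le d\le n$ and $A>0$. The subspace $\{x\in\C^d\mid x_{d+1-j}=\bar x_j\text{ for all }j\}$ is Lagrangian. Let $Q_d(A)$ be the set of points $e^{i\vartheta}x$, where $x$ lies in this subspace and $\pi|x|^2=2A$. It is an embedded copy of $(S^1\times S^{d-1})/\{\pm1\}$ on which $\lambda=\frac A\pi\,d\vartheta$. So it is Lagrangian, with period group $A\Z$. Define
\[
L_d(A):=Q_d(A)\times\{z\in\C\mid\pi|z|^2=A\}^{n-d}\subset\C^n .
\]
Then $\Amin(L_d(A))=A$. The universal cover is $\R^n$ if $d=2$ and $S^{d-1}\times\R^{n-d+1}$ if $d>2$. It is spin, and $h_p(L_d(A))=d-1$ for every $p$. On $L_d(A)$ we have $\mu_j=\mu_{d+1-j}$ for $j\le d$, and $\mu_1+\dots+\mu_d=2A$. Therefore
\begin{equation}\label{eq:quadric}
\sum_{j=1}^dv_j\mu_j\le A\max_{1\le j\le d}(v_j+v_{d+1-j})\quad\text{on }L_d(A),\qquad\text{for every }v\in\R^d.
\end{equation}
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
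Let $h=h(L)$. There are infinitely many primes $p$ with $h_p(L)=h$. For such a prime, let $k=\lfloor(h+1)(p-1)/2\rfloor+1$. Then
\begin{align*}
\hbar(L)&\le\frac{b_k(\mu(L))}{p}&&[\text{by Theorem~\ref{thm:key}}]\\
&\le\frac{k+n-1}{p}\,\delta&&[\text{by Lemma~\ref{lem:weights}(2)}]\\
&\le\Big(\frac{h+1}{2}+\frac np\Big)\delta&&[\text{by the choice of $k$}].
\end{align*}
Letting $p\to\infty$ proves the inequality.

We prove sharpness. Let $d=h+1$. The Lagrangian $L_d(1)$ lies in the convex toric domain $B^{2d}(2)\times B^2(1)^{n-d}$, whose diagonal is $2/d$. Thus $\Amin(L_d(1))=1=\frac{h+1}{2}\delta_\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gh}]
The inequality follows from Theorem~\ref{thm:key} and Lemma~\ref{lem:weights}(3).

We prove that the range of $k$ is optimal. Let $2\le d\le n$ and $k=\lfloor d(p-1)/2\rfloor$, which is the largest value excluded when $h_p(L)=d-1$. Define $v\in\Z^n_{\geq0}$ by $v_j=p-1$ for $j\le d/2$, by $v_{(d+1)/2}=\lfloor(p-1)/2\rfloor$ if $d$ is odd, and by $v_j=0$ otherwise. Then $\sum_jv_j=k$. By \eqref{eq:quadric}, $L_d(1)$ lies in the convex toric domain given by $\Omega=\{x\in[0,2]^n\mid\ip vx\le p-1\}$. By \eqref{eq:convex}, $\cgh{k}(X_\Omega)\le p-1<p\,\Amin(L_d(1))$.
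\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cap}]
(1): The torus $\mu^{-1}(\delta_\Omega,\dots,\delta_\Omega)$ shows that $c_L(X_\Omega)\geq\delta_\Omega$. Theorem~\ref{thm:main} with $h(L)=1$ shows that $c_L^{\mathrm{asph}}(X_\Omega)\le\delta_\Omega$.

(2): The inequality follows from Theorem~\ref{thm:main}. For equality, it suffices to show that $L_n(n\delta_\Omega/2)\subset X_\Omega$. In the concave case, $\Omega$ contains every $x\geq0$ with $\sum_jx_j=n\delta_\Omega$. Otherwise, averaging over permutations would place $(\delta_\Omega,\dots,\delta_\Omega)$ in the convex set $\R^n_{\geq0}\setminus\Omega$. For the ellipsoid, $1/\delta_\Omega=\sum_j1/a_j$, so $1/a_j+1/a_{n+1-j}=2/(n\delta_\Omega)$. Now apply \eqref{eq:quadric} with $v_j=1/a_j$.

(3): Every Lagrangian satisfies $h_2(L)+1\le n<2k$, so the first inequality is Theorem~\ref{thm:gh} with $p=2$. The second follows from $X_\Omega\subset N(\delta_\Omega)$ and $\cgh{k}(N(\delta))=(k+n-1)\delta$, which is \cite[Lemma 1.19]{GH18}.

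(4): Taking $v=e_1+\dots+e_k$ in \eqref{eq:convex} gives $\cgh{k}\le a_k$, so the upper bound follows from (3). By \eqref{eq:quadric}, the ellipsoid contains $L_n(a_k/2)$.

(5): Let $n=m+l$. If $l<m$, then $2m>n$. Theorem~\ref{thm:key} with $p=2$ and Lemma~\ref{lem:weights}(1) with $v=e_1+\dots+e_m$ give $2\hbar(L)\le b_m(\mu(L))\le1$ for every $L\subset B^{2m}(1)\times\C^l$. The value $1/2$ is attained by $L_m(1/2)$. If $l\geq m$, then $B^{2m}(1)\times\C^l$ contains $L_{2m}(1)$, by \eqref{eq:quadric}. Its compact subsets have displacement energy at most $1$, so the upper bound follows from \cite{Che98}.
\end{proof}

Finally, we record the consequence for Reeb chords. For oriented, spin, aspherical Legendrians it is contained in \cite{FL26}.

\begin{corollary}\label{cor:chord}
Let $X_\Omega$ be a convex or concave toric domain whose boundary is smooth and transverse to the radial vector field. Every closed connected Legendrian $\Sigma\subset\partial X_\Omega$ whose universal cover is spin has a Reeb chord of length at most $\frac{h(\Sigma)+1}{2}\delta_\Omega$.
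\end{corollary}

\begin{proof}
Suppose not. By compactness, there is $\ell>\frac{h(\Sigma)+1}{2}\delta_\Omega$ such that $\Sigma$ has no chord of length at most $\ell$. Mohnke's construction (\cite{Moh01}, see also \cite[Section 1]{CM18}) then gives Lagrangians $L\cong S^1\times\Sigma$ in $X_\Omega$ with $\Amin(L)$ arbitrarily close to $\ell$. Since $\tilde L=\R\times\tilde\Sigma$, this contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
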